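\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{assm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\hk}{\hat\kappa}
\newcommand{\op}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Quantum Steenrod operations in all even degrees]{Quantum Steenrod operations and $p$-curvature in all even degrees}
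\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the equivariant quantum Steenrod operation of a divisor class is the $p$-curvature of the equivariant quantum connection, for every conical symplectic resolution and every prime, as conjectured by J.~H.~Lee. We then remove the restriction to divisors. The big quantum connection extends to a flat connection over a divided power base, and its $p$-curvature is the quantum Steenrod operation in every even degree, up to an explicit Bockstein term. Both results also hold for closed semipositive manifolds.
\end{abstract}

\maketitle

\section{Background and Results}

\subsection{Context}
A divisor class $b$ on a symplectic manifold determines two endomorphisms of mod $p$ quantum cohomology. The \emph{quantum Steenrod operation} $\Sigma_b$ \cite{Fuk97,Wil20,SW22} is a $\Z/p$-equivariant count of spheres. The \emph{$p$-curvature} of the quantum connection is an algebraic expression in ordinary Gromov--Witten invariants.

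Lee \cite{Lee23} conjectured that they coincide in the torus-equivariant theory of any conical symplectic resolution. He proved this for the Springer resolution and all but finitely many primes, assuming that the analytic and algebraic shift operators agree. His method extends to resolutions with isolated fixed points on which multiplication by a divisor has simple spectrum.

Rezchikov \cite{Rez26b} has recently proved the non-equivariant analogue for integral divisors on closed semipositive manifolds. Two questions remain. The first is the original conjecture: symplectic resolutions are not compact, and their quantum product is classical unless one works equivariantly. The second concerns classes of degree greater than two, for which $\Sigma_b$ is defined but has had no $p$-curvature counterpart \cite[Remark 1.3]{Lee23}. We answer both.

\subsection{Main results}\label{ssec:results}
Let $p$ be any prime. Cohomology has coefficients in $\F$, and $\beta$ is the Bockstein. We write $H^*_{\Z/p}(\mathrm{pt})=\F[t]\oplus\theta\F[t]$ with $\beta\theta=t$. Let $(X,\omega)$ be a connected symplectic manifold with an action of a compact torus $\T$, possibly trivial.

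\begin{assm}\label{assm}
There are a $\T$-invariant compatible almost complex structure $J_0$, and a proper equivariant $J_0$-holomorphic map $\mu$ from $X$ to a unitary representation of $\T$, such that:
\begin{enumerate}[label=(\roman*)]
\item no $J_0$-holomorphic sphere has negative Chern number;
\item the inclusion of $X^{<\rho}=\{|\mu|<\rho\}$ in $X$ is a homotopy equivalence for all $\rho>0$.
\end{enumerate}
\end{assm}

This is in force throughout. It holds for all conical symplectic resolutions, and for all closed semipositive manifolds with $\T$ trivial (Section~\ref{ssec:targets}). Let $*$ be the equivariant quantum product. For $b\in H^2_\T(X)$, put $\partial_bq^A=\langle b,A\rangle q^A$ and $\nabla_b=t\partial_b+b\,*$.

\begin{thm}\label{thm:divisor}
For every prime $p$ and every $b\in H^2_\T(X;\F)$,
\begin{equation}
\Sigma_b=\nabla_b^p-t^{p-1}\nabla_b+t^{p-2}\theta\,(\beta b)*.
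\end{equation}
In particular $\Sigma_b=\nabla_b^p-t^{p-1}\nabla_b$ whenever $b$ lifts to an integral class. Thus Lee's conjecture holds for all conical symplectic resolutions and all primes.
\end{thm}

For higher degrees, fix any classes $c_1,\dots,c_m\in H^*_\T(X)$ of even degrees $\ge4$. In characteristic $p$, the big quantum product $*_\tau$ at $\sum\tau_jc_j$ is a series in the divided powers $\tau_j^{[k]}=\tau_j^k/k!$. By a \emph{direction} we mean a class of degree two or one of the $c_j$. Put $\partial_{c_j}=\partial/\partial\tau_j$, so that every direction $b$ has an operator $\nabla_b=t\partial_b+b\,*_\tau$.

The derivation $\partial_{c_j}^p$ sends $\tau_j^{[k]}$ to $\tau_j^{[k-p]}$. It is not a combination of the $\partial_b$, so the connection must be extended before its $p$-curvature makes sense. In Definition~\ref{defn:conn} we construct operators
\[
\nabla_{b,k}=t\,\partial_b^{p^k}+M_{b,k},\qquad k\ge0,
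\]
from $S^1\times\T$-equivariant counts of spheres with two marked points. They satisfy $\nabla_{b,0}=\nabla_b$, and $\nabla_{b,k}=\nabla_b$ for all $k$ if $|b|=2$.

\begin{thm}\label{thm:main}
The operators $\nabla_{b,k}$ commute with each other. For every direction $b$, the $p$-curvature $F_b=\nabla_b^p-t^{p-1}\nabla_{b,1}$ of this flat connection satisfies
\begin{equation}\label{eqn:main}
\Sigma_b=F_b+t^{p-2}\theta\,N_b .
\end{equation}
Here $\Sigma_b$ is the quantum Steenrod operation deformed by $\tau$, and $N_b$ is an operator of odd degree, not involving $\theta$, which equals $[\beta,M_{b,1}]$ at $\tau=0$. If $H^*_\T(X)$ is concentrated in even degrees, then
\begin{equation}\label{eqn:cong}
\Sigma_b=F_b,\qquad\text{and so}\qquad \Sigma_b\equiv(t\partial_b+b\,*_\tau)^p \pmod{t^{p-1}}.
\end{equation}
\end{thm}

The usual operation is the value at $\tau=0$. Since the $c_j$ are arbitrary, the theorem covers every class of positive even degree.

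With isolated fixed points, all the operations can then be computed from ordinary Gromov--Witten invariants mod $p$, whether or not divisors generate quantum cohomology. Let $K=\F(\lambda_1,\dots,\lambda_r)$ be the fraction field of $H^*_\T(\mathrm{pt})$. Let $\Fr$ be the substitution $q^A\mapsto q^{pA}$, $\lambda_i\mapsto\lambda_i^p-t^{p-1}\lambda_i$, expanded in powers of $t$.

\begin{thm}\label{thm:isolated}
Let $X$ be a conical symplectic resolution, with $\T$ containing the conical circle. Suppose that $X^\T$ is finite and that no tangent weight is divisible by $p$. Choose the $c_j$ so that $1$ and the directions span $H^*_\T(X)\otimes K$. For each primitive idempotent $e_i(\tau)$ of $*_\tau$ over $K$, there is a unique idempotent endomorphism
\[
\Pi_i=e_i(\tau)*_\tau+\,t\,\Pi_i^{(1)}+t^2\,\Pi_i^{(2)}+\cdots
\]
commuting with all the $\nabla_c$, and it is given by a recursion involving only $*_\tau$. For every $b\in H^*_\T(X)$, written as $b=\sum_i\chi_i(b)\,e_i(0)$, we have
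\begin{equation}
\Sigma_b=\sum_i\Fr(\chi_i(b))\,\Pi_i .
\end{equation}
\end{thm}

\begin{rem}
For general $X$ and $|b|\ge4$, we do not express $M_{b,1}$ through ordinary Gromov--Witten invariants. Its definition uses classical Steenrod operations on the moduli space.
\end{rem}

\subsection{Methods}
We compactify the space of maps $\mathbb P^1\to X$ by regarding their graphs as $2$-cycles in $X\times\mathbb P^1$. A class $c$ on $X\times\mathbb P^1$ can be integrated over the universal cycle. The result $\kappa(c)$ is a mod $p$ class on the whole compactification, including the locus of multiply covered bubbles.

Let $\eta$ be the rotation-equivariant class of $0\in\mathbb P^1$, and put $\hk_b=\kappa(b\eta)$. We prove two facts about this class.
\begin{enumerate}[label=(\roman*)]
\item Inserting $\hk_b$ into a count has the effect of applying $\nabla_b$ (Proposition~\ref{prop:split}).
\item Inserting its classical total Steenrod power gives $\Sigma_b$ (Proposition~\ref{prop:compare}).
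\end{enumerate}
For (ii), we let the $p$ marked points move freely, slide the constraint on their positions from the roots of unity to $0$, and then integrate the points out. Theorem~\ref{thm:main} follows by expanding the Steenrod power. These steps do not use torus fixed points or shift operators.

\subsection{Related work}
The closest work is Rezchikov's \cite{Rez26b}. Following an idea of Givental (see \cite{Giv96}), he realizes $\nabla_b$, for an integral divisor $b$, as the insertion of the Chern class of a line bundle on the Uhlenbeck compactification. In degree two, $\hk_b$ plays the role of that Chern class. Several steps in our proof of (i) have counterparts in his paper: integration over a compactification with singularities of codimension two, the vanishing in Lemma~\ref{lem:basic}, and the degeneration to two spheres with the value at the node forgotten. He obtains $\Sigma_b$ as the Euler class of a sum of twists of the line bundle, which is special to degree two. Here that step is replaced by the compactification by cycles and Lemma~\ref{lem:power}.

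Earlier cases of the non-equivariant conjecture are Calabi--Yau threefolds \cite{BLP26} and the first Chern class of a monotone manifold \cite{PS26}; the latter refines \cite{Che24}. There are analogues in quasimap $K$-theory \cite{BL25}, in noncommutative geometry \cite{Rez26a,Che26}, and for abstract field theories \cite{Sei26}. The use of Steenrod operations of idempotents to split the quantum connection, which underlies Theorem~\ref{thm:isolated}, comes from the monotone case \cite{Che24,Sei25,PS26}. Classes obtained by integrating over a space of cycles are classical; compare \cite{Alm62}.

\subsection{Organization of the paper}
Section~\ref{sec:top} contains the topological tools. Section~\ref{sec:moduli} constructs the moduli spaces and the operators. Section~\ref{sec:conn} extends the connection and computes its $p$-curvature. Section~\ref{sec:proofs} proves the three theorems.

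\section{Cycles and power operations}\label{sec:top}
Spaces in this section are locally compact, separable and metrizable. We use sheaf cohomology \cite{Bre97}, and $H^{BM}_k$ is the dual of $H^k_c$.

\subsection{Pseudomanifolds}
Write $\dim Z\le d$ if $H^k_c(Z;\mathcal F)=0$ for all sheaves $\mathcal F$ and all $k>d$. This holds if the compact subsets of $Z$ have covering dimension at most $d$.

\begin{lem}\label{lem:dim}
Let $f_1,f_2,\dots$ be continuous real functions separating the points of $Z$. Suppose that $Z$ is covered by the images of countably many manifolds of dimension $\le d$, on which the $f_i$ pull back to smooth functions. Then $\dim Z\le d$.
\end{lem}
\begin{proof}
A compact subset is the inverse limit of its images under $(f_1,\dots,f_k)$. These images have Hausdorff dimension, hence covering dimension, at most $d$. The bound passes to inverse limits of compact spaces.
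\end{proof}

A \emph{$d$-pseudomanifold} is a space $Z$ with an open subset $Z^\circ$ which is an oriented $d$-manifold, such that $\dim(Z\setminus Z^\circ)\le d-2$. Then $H^d_c(Z^\circ)\cong H^d_c(Z)$, also with integer coefficients. So $Z$ has a fundamental class $[Z]$, and an element of $H_d^{BM}(Z)$ is determined by its restriction to $Z^\circ$.

\begin{lem}\label{lem:slice}
\begin{enumerate}[label=(\roman*)]
\item Let $f:Z\to N$ be a map from a $d$-pseudomanifold to a manifold. Suppose $f|_{Z^\circ}$ is smooth and transverse to a closed cooriented submanifold $N'$ of codimension $l$. Let $g:f^{-1}(N')\to Z'$ be a proper map to a $(d-l)$-pseudomanifold. Suppose that $g^{-1}(Z'^\circ)=Z^\circ\cap f^{-1}(N')$, and that $g$ identifies this set with $Z'^\circ$ as an oriented manifold. Then $g_*$ sends the cap product of $[Z]$ with the Thom class of $N'$ to $[Z']$.
\item Let $W$ be a space over $[0,1]$ whose end fibers $W_0,W_1$ are $d$-pseudomanifolds. Suppose an open set $W^\circ$ is an oriented topological $(d+1)$-manifold, meeting the ends in its boundary $W_1^\circ-W_0^\circ$, and that $\dim(W\setminus W^\circ)\le d-1$. Then $\int_{W_0}\gamma=\int_{W_1}\gamma$ for all $\gamma\in H^d_c(W)$.
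\end{enumerate}
\end{lem}
\begin{proof}
In (i) the cap product lies in $H^{BM}_{d-l}(f^{-1}(N'))$. Its image agrees with $[Z']$ over $Z'^\circ$ by transversality, and so everywhere. In (ii) the map $H^d_c(W^\circ)\to H^d_c(W)$ is onto, so Stokes' theorem on $W^\circ$ applies.
\end{proof}

\subsection{Integration over cycles}
A \emph{family of cycles} in a manifold $Y$ over a space $Z$ is a weakly continuous family of $2$-currents $\Gamma_z$, together with a closed set $S\subset Z\times Y$ for which $\pi:S\to Z$ is proper. We require each $\Gamma_z$ to be the pushforward of a closed oriented surface, possibly disconnected, under a smooth map with image $S_z$.

The fibers $S_z$ have dimension $\le2$, so $R^k\pi_*\Z=0$ for $k>2$. The stalk of $R^2\pi_*\Z$ at $z$ is the direct limit of $H^2(O;\Z)$ over neighborhoods $O$ of $S_z$. For $z'$ near $z$ we have $S_{z'}\subset O$. The value of a class in $H^2(O;\Z)$ on $\Gamma_{z'}$ is an integer, and it is continuous in $z'$ because it is computed by a closed form. Evaluation on the cycles is therefore a map of sheaves $R^2\pi_*\Z\to\Z$. We obtain
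\[
\tr:R\pi_*\Z\longrightarrow R^2\pi_*\Z[-2]\longrightarrow\Z[-2].
\]
Its mod $p$ reduction gives a map $\tr:H^*(S)\to H^{*-2}(Z)$, and likewise with compact supports. It satisfies the projection formula and commutes with $\beta$. For a bundle of embedded spheres it is integration along the fiber. For $c\in H^*(Y)$ put
\[
\kappa(c)=\tr(c|_S)\in H^{|c|-2}(Z).
\]

\begin{lem}\label{lem:kappa}
The class $\kappa(c)=\kappa_\Gamma(c)$ depends only on the currents. It commutes with pullback in $Z$ and is additive in $\Gamma$. For a smooth map $f:Y\to Y'$ we have $\kappa_{f_*\Gamma}(c)=\kappa_\Gamma(f^*c)$.
\end{lem}
\begin{proof}
For two families use the union of their sets $S$, and for $f_*\Gamma$ use the image of $S$. Each claim then compares two morphisms from a complex in degrees $\le2$ to $\Z[-2]$. Such a morphism is determined by its effect on the stalks of the second cohomology sheaf, where the claims are immediate.
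\end{proof}

\subsection{Power operations}
Let $P^i$ be the reduced powers, with $P^i=\mathrm{Sq}^{2i}$ if $p=2$. On a space with a given class $t$ of degree two which lifts to $\Z$, define an additive operation
\begin{equation}
\Q x=\sum_{i=0}^{n-1}(-t^{p-1})^{n-1-i}P^ix,\qquad |x|=2n.
\end{equation}
It is the identity in degree two.

\begin{lem}\label{lem:Q}
For $x$ of even degree, $\Q(tx)=tx^p$.
\end{lem}
\begin{proof}
Let $|x|=2n$. The Cartan formula gives $P^i(tx)=tP^ix+t^pP^{i-1}x$. Hence the sum defining $\Q(tx)$ telescopes to $tP^nx=tx^p$.
\end{proof}

Let $I\to Z$ be a principal $\Z/p$-bundle, with characteristic classes $\theta$ and $t=\beta\theta$. For a space $W$ over $Z$, let $W^I\to Z$ be the twisted fiber power, with fibers $\mathrm{Map}(I_z,W_z)$. For $c\in H^*(W)$ of even degree, Steenrod's external power pulls back to a class $P(c)\in H^{p|c|}(W^I)$. The operation $P$ is natural and multiplicative, and takes Thom classes to Thom classes. For $W=Z$ it is the total Steenrod power \cite[Chapter VII]{SE62}, which in our notation is
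\begin{equation}\label{eqn:St}
\St(x)=x^p-t^{p-1}\Q x+t^{p-2}\theta\,\beta\Q x .
\end{equation}
This formula is unchanged if $(t,\theta)$ is rescaled by an element of $\F^\times$.

\begin{lem}\label{lem:power}
Consider a family of cycles over a $d$-pseudomanifold $Z$ which is a bundle of embedded spheres over $Z^\circ$. Then $S^I$ is a $(d+2p)$-pseudomanifold. For $c\in H^*(Y)$ of even degree and $\gamma\in H^*_c(Z)$,
\[
\int_{S^I}P(c)\,\gamma=\int_Z\St(\kappa(c))\,\gamma .
\]
\end{lem}
\begin{proof}
The map $\pi^I:S^I\to Z$ is proper with fibers of dimension $\le2p$. The first claim follows from the Leray spectral sequence over $Z\setminus Z^\circ$.

The twisted tensor power $\mathcal K\mapsto\mathcal K^{\otimes I}$ of complexes of sheaves of $\F$-vector spaces preserves quasi-isomorphisms. It therefore defines a non-additive functor on the derived category of $Z$. This is Steenrod's construction; see \cite[Section 2]{Lon21}. It sends $\F[-2n]$ to $\F[-2np]$, and by the K\"unneth formula it sends $R\pi_*\F$ to $R\pi^I_*\F$. On cohomology classes, viewed as morphisms, it induces $P$. Let $|c|=2n$, and apply the functor to
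\[
\F[-2n]\xrightarrow{\ c\ }R\pi_*\F\xrightarrow{\ \tr\ }\F[-2].
\]
We get $\tr^{\otimes I}(P(c))=\St(\kappa(c))$.

Over $Z^\circ$, the morphism $\tr^{\otimes I}$ is integration along the fiber $(S^2)^p$. Every class in $H^{d+2p}_c(S^I)$ comes from the part over $Z^\circ$, so $\int_{S^I}=\int_Z\circ\,\tr^{\otimes I}$. The projection formula finishes the proof.
\end{proof}

\section{Regularity of moduli spaces}\label{sec:moduli}
We use three standard analytic results, each for curves in a compact region and with a finite-dimensional parameter. They are Gromov compactness \cite[Chapter 5]{MS12}, generic transversality for simple stable maps and graphs \cite[Chapters 6 and 8]{MS12}, and gluing of regular curves with transverse evaluation maps at the nodes (\cite[Chapter 10]{MS12}, \cite[Section 6]{RT95}).

\subsection{Targets}\label{ssec:targets}
A conical symplectic resolution is a holomorphic symplectic variety $X$ whose affinization $X\to X_0$ is a projective resolution, with a $\mathbb C^\times$-action that scales the symplectic form and contracts $X_0$ to a point. Let $\T$ be a compact torus acting algebraically and commuting with $\mathbb C^\times$, and let $\omega$ be an invariant K\"ahler form. Homogeneous generators of $\mathbb C[X_0]$ of positive weight give a proper equivariant map $\mu$. Assumption~\ref{assm}(i) holds because $c_1(X)=0$. Part (ii) holds because $|\mu|$ increases strictly from $0$ to $\infty$ along each $\mathbb R_{>0}$-orbit outside $\mu^{-1}(0)$.

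For a closed semipositive manifold with $\T$ trivial, take $\mu=0$ and a generic $J_0$ \cite[Section 6.4]{MS12}.

\subsection{Maximum principle}
Let $S^1$ rotate $C=\mathbb P^1$. The point $0$ is the input and $\infty$ is the output. Let $B$ be a closed oriented manifold with a principal $S^1\times\T$-bundle, and write $Y_B\to B$ for the associated bundle with fiber $Y$. We normalize $t$ to be the Euler class of $(T_0C)_B$; the opposite convention changes the sign of $t$ in $\nabla_b$. The class $\eta\in H^2(C_B)$ of the section $0$ then satisfies
\begin{equation}\label{eqn:eta}
\eta|_0=t,\qquad\eta|_\infty=0.
\end{equation}

A \emph{datum} is a pair $(J,\nu)$ consisting of a compatible almost complex structure on $TX$ and an inhomogeneous term. Both depend on the point of $(X\times C)_B$, and we require $(J,\nu)=(J_0,0)$ where $|\mu|\ge4$. A \emph{solution} is a point $w\in B$ together with a map $u:C_w\to X_w$ satisfying $\bar\partial_Ju=\nu$. Its graph is pseudoholomorphic for a tame almost complex structure on $X_w\times C_w$. A \emph{stable solution} is such a graph with trees of $J$-holomorphic spheres attached in the fibers over $C_w$.

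\begin{lem}\label{lem:max}
Fix $B$ and $E>0$, and take a datum sufficiently $C^\infty$-close to $(J_0,0)$. Suppose a stable solution of degree $A$, with $\omega(A)\le E$, meets $X^{<4}$. Then its image under $\mu$ has diameter less than $1$, its bubbles have nonnegative Chern numbers, and $A$ is the class of a connected genus zero $J_0$-curve in $\{|\mu|\le4\}$.
\end{lem}
\begin{proof}
The function $|\mu\circ u|^2$ is subharmonic where it exceeds $16$. If its maximum exceeded $16$, it would be constant on the connected domain, a contradiction. So all these curves lie in the compact set $\{|\mu|\le4\}$.

Suppose one of the assertions failed for a sequence of data tending to $(J_0,0)$. Apply Gromov compactness to the offending solutions or bubbles. The limit is a connected $J_0$-curve, on which $\mu$ is constant and whose Chern number is nonnegative. This is a contradiction in each case.
\end{proof}

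We always take data this small. Fix $U=X^{<\rho}$ with $\rho\le3$. Stable solutions with output in $U$ lie in $X^{<4}$, where the datum can be perturbed freely. By Assumption~\ref{assm}(ii), $H^*(U_B)=H^*(X_B)$.

\subsection{Compactification by cycles}
Let $\M_A$ be the space of solutions of degree $A$ with $u(\infty)\in U$. Enlarge it to the space of stable solutions with marked points over $0$ and $\infty$, the latter mapping to $U$. From each of these retain only $w$, the two marked values, and the current defined by the curve in $(X\times C)_B$. Call the resulting space $\Mb_A$.

By Gromov compactness, $\ev_\infty:\Mb_A\to U_B$ is proper and $\M_A$ is an open subset. The image of a stable solution is the support of its current, and images converge under Gromov convergence. So $\Mb_A$ carries a family of cycles $(\Gamma,S)$, which is a bundle of embedded spheres over $\M_A$.

Let $D\subset C_B$ be a finite covering of $B$ disjoint from $0$ and $\infty$. We write $\Mb_A(D)$ for the space which also records the values at marked points over $D$. Its elements are points $z\in\Mb_A$ together with a point of $S_z$ above each point of $D_w$.

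\begin{prop}\label{prop:regular}
For generic data, $\Mb_A$ and $\Mb_A(D)$ are pseudomanifolds with open part $\M_A$, of dimension $d=\dim B+\dim_{\mathbb R}X+2c_1(A)$.
\end{prop}
\begin{proof}
By transversality, $\M_A$ is an oriented $d$-manifold. A stable solution with bubbles has an underlying simple one with the same image and the same marked values \cite[Proposition 6.1.2]{MS12}. The degree $A'$ of the latter satisfies $c_1(A')\le c_1(A)$, by Lemma~\ref{lem:max}. Simple stable solutions of a given type, with $e\ge1$ nodes and with marked points over the prescribed points of $C_w$, form a manifold of dimension
\[
\dim B+\dim_{\mathbb R}X+2c_1(A')-2e\le d-2 .
\]
The original current is a sum of the simple components with integer multiplicities. Hence countably many such manifolds cover the complement of $\M_A$. Apply Lemma~\ref{lem:dim}, using smooth functions of the marked values and the integrals of a countable dense set of compactly supported $2$-forms.
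\end{proof}

\subsection{The operators}\label{ssec:operators}
A \emph{tautological class} is an expression formed from $t$ and the classes $\kappa(c)$, for $c\in H^*_{S^1\times\T}(X\times C)$, by sums, products and Steenrod operations. Such an expression $\alpha$ has a value $\alpha(\Gamma)$ on any family of cycles lying in the fibers of $(X\times C)_B\to B$. Define $\langle\alpha\rangle_A:H^*(X_B)\to H^*(U_B)=H^*(X_B)$ by
\begin{equation}\label{eqn:pushpull}
\int_{U_B}\langle\alpha\rangle_A(x)\,y=\int_{\Mb_A}\alpha\;\ev_0^*x\;\ev_\infty^*y,\qquad y\in H^*_c(U_B).
\end{equation}

This does not depend on $\rho$. It does not depend on the datum either, by Lemma~\ref{lem:slice}(ii) for a generic path of data. It commutes with pullback along any smooth map $B_1\to B$. To see this, factor the map through its graph in $B_1\times B$. Use pulled-back data for the projection and Lemma~\ref{lem:slice}(i) for the embedding. Letting $B$ run through products of projective spaces, we obtain an endomorphism $\langle\alpha\rangle_A$ of $H^*_\T(X)[t]$.

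For $b\in H^*_\T(X)$ put
\[
\kappa_b=\kappa(b),\qquad \hk_b=\kappa(b\eta),\qquad e^{\tau\kappa}=\prod_{j=1}^m\sum_{k\ge0}\tau_j^{[k]}\kappa_{c_j}^k .
\]
Let $R$ be the ring of formal series over $\F$ in the divided powers of the $\tau_j$ and in symbols $q^A$. Here $A\in H_2(X;\Z)$ is zero or has $\omega(A)>0$, and only finitely many $A$ may occur below any bound on $\omega(A)$. By Lemma~\ref{lem:max},
\[
\op{\alpha}=\sum_Aq^A\langle\alpha\,e^{\tau\kappa}\rangle_A
\]
acts $R[t]$-linearly on such series with coefficients in $H^*_\T(X)[t]$. If $|b|=2$, then $\kappa_b$ is the number $\langle b,A\rangle$. So for every direction $b$ and every $x\in H^*_\T(X)$,
\begin{equation}\label{eqn:derivative}
\partial_b\big(\op{\alpha}x\big)=\op{\kappa_b\,\alpha}x .
\end{equation}

Now take $B=L\times B'$, where $L=S^{2N+1}/(\Z/p)$ and $B'$ approximates $B\T$. The rotation group is reduced to $\Z/p$. The set $\Omega\subset C$ of $p$th roots of unity then gives a principal $\Z/p$-bundle $I=\Omega_B\subset C_B$, and an evaluation map $\ev_I:\Mb_A(I)\to(X_B)^I$.

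\begin{defn}\label{defn:qst}
For $b\in H^*_\T(X)$ of even degree, the \emph{quantum Steenrod operation} is defined, in the limit over these $B$, by
\[
\int_{U_B}\Sigma_b(x)\,y=\sum_Aq^A\int_{\Mb_A(I)}\ev_I^*P(b)\;e^{\tau\kappa}\;\ev_0^*x\;\ev_\infty^*y .
\]
\end{defn}

\begin{rem}
At $\tau=0$ this is the operation of \cite{SW22} and \cite[Section 2.3]{Lee23}, with the incidence cycles replaced by the classes they represent. For $T^*(G/B)$, Lee also allows noncompact input and output cycles whose images under $\mu$ lie in two linear subspaces meeting only at $0$. By Lemma~\ref{lem:max}, the correspondence moves supports by less than $1$ in $\mu$. Its output therefore has compact intersection with the second cycle, and his count is the Poincar\'e pairing of $\Sigma_b(x)$ with that cycle.
\end{rem}

\section{$p$-curvature of the big quantum connection}\label{sec:conn}

\subsection{The connection}
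The coefficient of $q^A\prod_j\tau_j^{[k_j]}$ in $\int(b*_\tau x)\,y$ is the equivariant Gromov--Witten invariant with insertions $x,b,y$ and $k_j$ copies of each $c_j$. As in \cite[Section 7.3]{MS12}, it counts solutions with the first three marked points fixed at $0,1,\infty$ and the others free. Rotation of the domain plays no part in this count.

\begin{lem}\label{lem:basic}
We have $\op{1}=\mathrm{id}$, and $\op{\hk_b}=b\,*_\tau$ for every $b\in H^*_\T(X)$.
\end{lem}
\begin{proof}
For $A=0$ the datum $(J_0,0)$ is regular, and $\Mb_0=U_B$ parametrizes constant maps. There $\kappa_c=0$ and $\hk_b=b$, which gives the terms of degree zero.

Let $A\ne0$, and put $d'=\dim B'+\dim_{\mathbb R}X+2c_1(A)$. Up to sign, the coefficients of $t^j$ in the two operators are given by $\int\gamma$ and $\int\hk_b\gamma$ over the moduli space for $B=\mathbb{CP}^j\times B'$. This space has dimension $d'+2j$. Here $\gamma$ is the product of $\ev_0^*x\,\ev_\infty^*y$ with a monomial in the $\kappa_{c_i}$, where $x\in H^*(X_{B'})$ and $y\in H^*_c(U_{B'})$.

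First consider a datum $(J,0)$ with $J$ generic among structures depending only on the point of $X_{B'}$. This datum need not be regular. Let $Z$ be the space of stable $J$-spheres of degree $A$ in the fibers of $X_{B'}$, with two marked points and output in $U$, where again only the marked values and the current are retained. The underlying simple stable maps form manifolds of dimension at most $d'+4-6$. By Lemma~\ref{lem:dim}, $\dim Z\le d'-2$. The total space $S_Z$ of its family of cycles thus has $\dim S_Z\le d'$.

Projection to $X_{B'}$ gives proper maps $\Mb_A\to Z$ and $S\to S_Z$. By Lemma~\ref{lem:kappa}, $\gamma$ is pulled back from $H_c^*(Z)$. So $\gamma=0$ if it has degree $d'+2j$. If instead $\hk_b\gamma$ has that degree, write $\hk_b\gamma=\tr(\eta\cdot b\gamma)$. The class $b\gamma$ is pulled back from $H_c^{d'+2j}(S_Z)$, which vanishes for $j>0$.

Now take a sequence of generic data converging to $(J,0)$. The spaces $\Mb_A$ form a family over $\mathbb N\cup\{\infty\}$ which is proper over $U_B$ and carries a family of cycles. By proper base change, a compactly supported class vanishing on the fiber over $\infty$ vanishes on all but finitely many fibers. Hence, for generic data, $\int\gamma=0$ for all $j$, and $\int\hk_b\gamma=0$ for $j>0$.

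Finally let $j=0$, so that $\eta$ is also the class of the section $1$. If $\gamma$ has $k$ factors $\kappa_{c_i}$, then $\int\hk_b\gamma$ is an integral over the $(k+1)$-fold fiber power of $S$, as at the end of the proof of Lemma~\ref{lem:power}. By Lemma~\ref{lem:slice}(i), the factor $\eta$ fixes the point carrying $b$ at $1$. What remains is the Gromov--Witten invariant described above.
\end{proof}

\begin{defn}\label{defn:conn}
For a direction $b$ and $k\ge0$, put
\[
\hk_{b,k}=\Q^k\hk_b,\qquad M_{b,k}=\op{\hk_{b,k}},\qquad\nabla_{b,k}=t\,\partial_b^{p^k}+M_{b,k}.
\]
\end{defn}

Lemma~\ref{lem:basic} says that $\nabla_{b,0}=\nabla_b$. By \eqref{eqn:derivative}, the derivation $\partial_b^{p^k}$ inserts $\kappa_b^{p^k}$. The next lemma shows that $\hk_{b,k}$ is related to this class exactly as $\hk_b$ is related to $\kappa_b$.

\begin{lem}\label{lem:poles}
The class $\hk_{b,k}$ is additive in the family of cycles. It equals $t\kappa_b^{p^k}$ on families in $(X\times\{0\})_B$, and it vanishes on families in $(X\times\{\infty\})_B$.
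\end{lem}
\begin{proof}
For $k=0$ use Lemma~\ref{lem:kappa}, \eqref{eqn:eta} and the projection formula. The general case follows by induction from Lemma~\ref{lem:Q}.
\end{proof}

\subsection{A degeneration argument}

\begin{prop}\label{prop:split}
Let $\alpha$ be a product of classes $\hk_{c,l}$, and let $x\in H^*_\T(X)$. Then
\[
\op{\hk_{b,k}\,\alpha}x=\nabla_{b,k}\big(\op{\alpha}x\big).
\]
\end{prop}
\begin{proof}
For $0<r\le1$ let $C_r=\{(z,rz)\}\subset C\times C$, and let $C_0=(C\times\{0\})\cup(\{\infty\}\times C)$. These curves are invariant under diagonal rotation. Each contains the input $(0,0)$ and the output $(\infty,\infty)$. Choose a small generic datum on $(X\times C\times C)_B$ and restrict it to each $C_r$. Lemma~\ref{lem:max} holds for this compact family of domains, with the same proof.

Let $W\to[0,1]$ be the space of stable solutions of degree $A$ over the $C_r$ with output in $X^{<1}$. We retain $r$, $w$, the input and output values, and the current. We do not retain a value at the node of $C_0$. By the argument of Proposition~\ref{prop:regular}, the locus with bubbles has dimension $\le d-1$ in $W$, and $\le d-2$ in $W_0$ and $W_1$. By the gluing theorem, its complement is an oriented manifold with boundary. So Lemma~\ref{lem:slice}(ii) applies, and $W_1=\Mb_A$.

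To describe $W_0$, use the data on the two components of $C_0$ to form $\Mb_{A'}$, with output in $X^{<2}$, and $\Mb_{A''}$, with output in $X^{<1}$. Adding the cycles $\Gamma'$ and $\Gamma''$ and forgetting the intermediate value gives a proper map
\[
g:\coprod_{A'+A''=A}\Mb_{A'}\times_{X_B}\Mb_{A''}\longrightarrow W_0 .
\]
The preimage of $W_0^\circ$ is the set of pairs without bubbles, which is cut out transversely. So Lemma~\ref{lem:slice}(i) applies to $\ev_\infty\times\ev_0$ and the diagonal of $X_B\times X_B$. (It does not require the fiber product to be a pseudomanifold.) Capping with the Thom class of the diagonal commutes with proper pushforward along $\ev_\infty$ in the first factor. Consequently, if a class on $W_0$ pulls back under $g$ to a sum of terms $\alpha'(\Gamma')\,\alpha''(\Gamma'')$, it defines the operator which is the corresponding sum of the terms
\[
\sum_{A'+A''=A}\langle\alpha''\rangle_{A''}\circ\langle\alpha'\rangle_{A'}.
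\]

The two projections $C\times C\to C$ give two families of cycles $\Gamma_1,\Gamma_2$ over $W$. Consider
\[
\Xi=\hk_{b,k}(\Gamma_2)\;\alpha(\Gamma_1)\;e^{\tau\kappa}(\Gamma_1).
\]
On $W_1$ the two families coincide, so $\Xi$ defines $\op{\hk_{b,k}\alpha}$. On $W_0$, after pullback by $g$, the family $\Gamma_1$ is $\Gamma'$ plus the projection of $\Gamma''$ to $X\times\{\infty\}$. The family $\Gamma_2$ is $\Gamma''$ plus the projection of $\Gamma'$ to $X\times\{0\}$. Lemmas~\ref{lem:kappa} and~\ref{lem:poles} give
\[
g^*\Xi=\Big(t\kappa_b^{p^k}(\Gamma')+\hk_{b,k}(\Gamma'')\Big)\,\alpha(\Gamma')\;e^{\tau\kappa}(\Gamma')\,e^{\tau\kappa}(\Gamma'').
\]
Comparing the two ends and summing over $A$, we find
\[
\op{\hk_{b,k}\alpha}=\op{1}\circ\op{t\kappa_b^{p^k}\alpha}+M_{b,k}\circ\op{\alpha}.
\]
Lemma~\ref{lem:basic} and \eqref{eqn:derivative} turn this into the claim.
\end{proof}

\begin{cor}\label{cor:pcurv}
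The operators $\nabla_{b,k}$ commute, and $F_b=\op{\hk_b^p-t^{p-1}\Q\hk_b}$.
\end{cor}
\begin{proof}
By induction, $\nabla_{b_1,k_1}\cdots\nabla_{b_l,k_l}x=\op{\hk_{b_1,k_1}\cdots\hk_{b_l,k_l}}x$ for $x\in H^*_\T(X)$. This proves both identities on such $x$. It remains to see that the commutators and $F_b$ are $R[t]$-linear. For the commutators, this holds because the derivations commute. For $F_b$, take $f\in R$ and note that
\[
[\nabla_b^p,f]=(\mathrm{ad}\,\nabla_b)^pf=t^p\partial_b^pf=[t^{p-1}\nabla_{b,1},f].\qedhere
\]
\end{proof}

\section{$p$-curvature and quantum Steenrod operations}\label{sec:proofs}

\subsection{Comparison of the two operations}

\begin{prop}\label{prop:compare}
For every $b\in H^*_\T(X)$ of even degree, $\Sigma_b=\op{\St(\hk_b)}$.
\end{prop}
\begin{proof}
Take $B$ and $I$ as in Definition~\ref{defn:qst}. For $0\le r\le1$, the map $\zeta\mapsto r\zeta$ from $\Omega$ to $C$ is $\Z/p$-equivariant. It therefore defines a section $\iota_r$ of $(C_B)^I\to B$. The section $\iota_0$ is the twisted power of the section $0$, so its dual class is $P(\eta)$. By homotopy, the same is true of $\iota_1$.

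Let $S\to\Mb_A$ be the universal cycle, and let $f:S^I\to(C_B)^I$ be the projection. Over $\M_A$ we have $S^I=\M_A\times_B(C_B)^I$, so there $f$ is transverse to $\iota_1$. Moreover $f^{-1}(\iota_1)=\Mb_A(I)$, which is a pseudomanifold by Proposition~\ref{prop:regular}. For $\gamma\in H^*_c(\Mb_A)$, Lemmas~\ref{lem:slice}(i) and~\ref{lem:power} give
\[
\int_{\Mb_A(I)}\ev_I^*P(b)\,\gamma=\int_{S^I}P(b)P(\eta)\,\gamma=\int_{S^I}P(b\eta)\,\gamma=\int_{\Mb_A}\St(\hk_b)\,\gamma .
\]
Take $\gamma=e^{\tau\kappa}\,\ev_0^*x\,\ev_\infty^*y$. The bundle $I$ is the reduction to $\Z/p$ of the bundle rotating $C$, so the class $t$ in \eqref{eqn:St} is the rotation parameter. By base change (Section~\ref{ssec:operators}), the right side defines $\op{\St(\hk_b)}$, where $\op{\cdot}$ is extended $\theta$-linearly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Flatness is Corollary~\ref{cor:pcurv}. Proposition~\ref{prop:compare} and \eqref{eqn:St} give
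\[
\Sigma_b=\op{\hk_b^p-t^{p-1}\Q\hk_b}+t^{p-2}\theta\,\op{\beta\Q\hk_b}.
\]
The first term is $F_b$, so \eqref{eqn:main} holds with $N_b=\op{\beta\Q\hk_b}$. This operator has odd degree, so it vanishes if there is no odd cohomology. Both $\Mb_A$ and $U_B$ have integral fundamental classes, so Bocksteins integrate to zero on them. Hence \eqref{eqn:pushpull} gives $\langle\beta\alpha\rangle_A=[\beta,\langle\alpha\rangle_A]$ for $\alpha$ of even degree. This identifies $N_b$ at $\tau=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
Take $m=0$. Since $|b|=2$, we have $\partial_b^p=\partial_b$ and $\Q\hk_b=\hk_b$, so $\nabla_{b,1}=\nabla_b$. Since $\tr$ commutes with $\beta$ and $\beta\eta=0$, we have $\beta\hk_b=\hk_{\beta b}$. Thus $N_b=(\beta b)*$ by Lemma~\ref{lem:basic}.
\end{proof}

\subsection{Isolated fixed points}
On even classes $\St$ is a ring homomorphism, and $\hk_{\lambda b}=\lambda\hk_b$ for $\lambda\in H^*_\T(\mathrm{pt})$. By Proposition~\ref{prop:compare}, $\Sigma_b$ is therefore additive in $b$, with $\Sigma_1=\mathrm{id}$ and $\Sigma_{\lambda b}=\Fr(\lambda)\Sigma_b$. We extend it by $\Sigma_{q^Ab}=q^{pA}\Sigma_b$.

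We need the quantum Cartan relation. It is \cite[Proposition 4.8]{SW22} in the closed monotone case, and it is used equivariantly in \cite[Remark 1.3]{Lee23}. We adapt the standard proof to our setting.

\begin{lem}\label{lem:cartan}
At $\tau=0$, we have $\Sigma_b\Sigma_c=\Sigma_{b*c}$ for $b,c$ of even degree.
\end{lem}
\begin{proof}
The constructions of Section~\ref{sec:moduli} apply componentwise to bundles of disjoint unions of marked spheres. The description of $W_0$ in Proposition~\ref{prop:split} applies to several nodes at once. Mark the orbits $\Omega$ and $r\Omega$ on $C$, for $0<r<1$, and insert $P(b)$ and $P(c)$ there. The limit $r\to0$ gives $\Sigma_b\Sigma_c$.

In the limit $r\to1$, a three-pointed sphere appears at each root of unity. The result is Definition~\ref{defn:qst} with $P(b)$ replaced by the output class $O$ of these $p$ spheres, a series with coefficients in $H^*((X_B)^I)$. By base change we can compute $O$ over $S^{2N+1}\times_{\Z/p}(B')^p$, where each sphere has its own parameter in $B'$, and then restrict to the diagonal $L\times B'$.

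Over this larger base, using one regular datum on all the spheres is regular. The moduli space is then $S^{2N+1}\times_{\Z/p}\big(\coprod_A\Mb_A(\{1\})\big)^p$. The external power commutes with pushforward, by the functoriality used in Lemma~\ref{lem:power}. So the part where all $p$ degrees equal $A$ contributes $q^{pA}P((b*c)_A)$ to $O$, where $b*c=\sum q^A(b*c)_A$.

The other tuples of degrees are permuted freely, and contribute transfers from the $p$-fold cover. Their contribution to the operator is a transfer along $S^{2N+1}\times U_{B'}\to L\times U_{B'}$. In degrees $\le2N$ this transfer vanishes, because every class upstairs is a pullback. Let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isolated}]
By the Bia{\l}ynicki-Birula decomposition, $H^*_\T(X)$ is free and concentrated in even degrees. As the tangent weights are nonzero mod $p$, localization identifies the ring $H^*_\T(X)\otimes K$ with a product of copies of $K$. Its primitive idempotents lift uniquely, order by order in $q$, to idempotents $e_i(\tau)$ of $*_\tau$, and these form a basis. Call an endomorphism \emph{flat} if it commutes with $\nabla_c$ for all directions $c$.

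A series $\Pi=\sum t^k\Pi^{(k)}$ with $\Pi^{(0)}=e_i(\tau)*_\tau$ is a flat idempotent exactly when, for all $k\ge1$,
\[
[c\,*_\tau,\Pi^{(k)}]=-\partial_c\Pi^{(k-1)},\qquad
\Pi^{(k)}-\Pi^{(0)}\Pi^{(k)}-\Pi^{(k)}\Pi^{(0)}=\sum_{0<l<k}\Pi^{(l)}\Pi^{(k-l)} .
\]
Write $\Pi^{(k)}$ in the basis of idempotents. For any two of them, some $c\,*_\tau$ has eigenvalues differing by a unit, since $1$ and the directions span. So the first equation determines the off-diagonal entries from the lower terms. The second determines the diagonal entries, which occur in it with coefficient $\pm1$. This proves uniqueness and gives the recursion.

Extend $\Sigma$ $\Fr$-semilinearly over $K$, and put $\Pi_i=\Sigma_{e_i(0)}$. For a direction $b$, the operator $\Sigma_b=F_b$ is flat by Theorem~\ref{thm:main}. Scalars in the image of $\Fr$ are killed by every $\partial_c$. Hence $\Pi_i$ is flat.

The flat endomorphism $G=\Pi_i^2-\Pi_i$ vanishes at $\tau=0$, by Lemma~\ref{lem:cartan}. Since $\partial_{c_j}\tau_j^{[k]}=\tau_j^{[k-1]}$, the equations $t\partial_{c_j}G=-[c_j*_\tau,G]$ show inductively that all its coefficients vanish. So $\Pi_i$ is idempotent.

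At $t=0$, the substitution $\Fr$ is the $p$th power map. By \eqref{eqn:cong}, $\Pi_i|_{t=0}$ is then multiplication by the $p$th power of $e_i(0)$ for $*_\tau$. This element is idempotent and agrees with $e_i(\tau)$ at $q=0$, so it equals $e_i(\tau)$. This proves existence. The formula for $\Sigma_b$ follows from semilinearity.
\end{proof}

\begin{exmp}
The congruence \eqref{eqn:cong} can be checked by hand in a small case. Let $X=\mathbb{CP}^2$ with hyperplane class $H$, let $b=H^2$, and take $p=5$. One line passes through two general points, and one conic through five. Modulo $\tau^{[k]}$ for $k\ge4$, this gives
\[
b*_\tau H=q+q\tau H,\qquad b*_\tau b=q^2\tau^{[2]}+(q+2q^2\tau^{[3]})H .
\]
Applying $\nabla_b$ five times, we find
\[
(\nabla_b^5\,1)|_{\tau=0}=q^3H+2tq^3+3t^2q^2H^2+2t^3q^2H .
\]
On the other hand, Lemma~\ref{lem:cartan} and Theorem~\ref{thm:divisor} give $\Sigma_b=(\nabla_H^5-t^4\nabla_H)^2$ at $\tau=0$. Since $\nabla_H^3\,1=q$, we have $\Sigma_b(1)\equiv q(\nabla_H+t)^7\,1$ modulo $t^4$. Expanding this mod $5$ gives the same four terms.
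\end{exmp}

\end{document}
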